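\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Curvature, Diameter, Clustered Algebraic Integers\\ and Almost Flat Solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the best constant in Gromov's almost flat theorem, for arbitrary metrics on $n$-dimensional solvmanifolds, has order $n^{-2}$. On \emph{every} closed $n$-manifold, the bound $|K|\diam^2\le c\,n^{-2}$ makes the maximal metabelian quotient of the fundamental group virtually nilpotent, and this order is again sharp. The proofs combine smoothing with dimension-independent bounds and a form of Dimitrov's theorem in which the degree does not appear.

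A polynomial bound in the unrestricted almost flat theorem is not proved here.
\end{abstract}

\tableofcontents

\section{Introduction}

\textbf{Almost flat metrics.} A closed connected Riemannian manifold $M=M^n$, $n\ge2$, is \emph{$\varepsilon$-flat} if its sectional curvature $K$ and its diameter $D$ satisfy
$$|K|\,D^2\le\varepsilon.$$
By the theorem of Gromov [Gr1978] and Ruh [Ru1982], there is an $\varepsilon=\varepsilon(n)>0$ for which every such $M$ is diffeomorphic to an infranilmanifold. In particular, $\Gamma=\pi_1(M)$ is virtually nilpotent.

\head{Dimension Problem.} How fast does the best $\varepsilon(n)$ decay as $n\to\infty$?

\medskip
The value given by Buser and Karcher [BK1981] is $\exp(-\exp(\exp n^2))$. The standard obstructions are \emph{solvmanifolds}, that is, quotients of simply connected solvable Lie groups by lattices.

\head{Example: an Anosov Map Spread over Many Directions.} Let $n\ge3$ and put
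$$k=\Big\lfloor\frac{n-1}2\Big\rfloor,\qquad a=\frac1k\log\frac{3+\sqrt5}2<\frac{0.97}k .$$
The roots of $x^{2k}+(-1)^k\,3x^k+1$ are simple, they have moduli $e^{\pm a}$, and none of them is a negative real number. Let $T\in SL_{n-1}(\Z)$ be the companion matrix of this polynomial, with a diagonal entry $1$ added if $n$ is even. Then $T$ lies on a real one-parameter subgroup, so its mapping torus is a solvmanifold.

For a suitable inner product, $\R^{n-1}$ splits orthogonally as $E_+\oplus E_-\oplus E_0$, where $T$ acts on $E_\pm$ as $e^{\pm a}$ times an isometry and acts trivially on $E_0$. The metric
$$dt^2+\delta^2\big(e^{-2at}|dy_+|^2+e^{2at}|dy_-|^2+|dy_0|^2\big)$$
descends to the mapping torus. Its curvature operator is diagonal with entries in $\{0,\pm a^2\}$, and its diameter tends to $1/2$ as $\delta\to0$. For small $\delta$, therefore,
$$|K|\,D^2<\frac1{(n-2)^2},\leqno[\mathrm{Sol}]$$
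while the metabelian group $\Gamma=\Z\ltimes_T\Z^{n-1}$ is not virtually nilpotent.

\subsection{The Threshold $n^{-2}$}

The order of $[\mathrm{Sol}]$ cannot be improved, whatever the solvmanifold and whatever the metric on it. Write $\Gamma'=[\Gamma,\Gamma]$ and $\Gamma''=[\Gamma',\Gamma']$.

\head{1.1.A. Metabelian $1/n$-Theorem.} \emph{There is an absolute constant $c>0$ such that, for every closed $n$-manifold with}
$$|K|\le1,\qquad D\le\frac cn,$$
\emph{the group $\Gamma/\Gamma''$ is virtually nilpotent. So is every quotient of $\Gamma$ with nilpotent commutator subgroup, for instance every image of $\Gamma$ in a connected solvable Lie group.}

\medskip
Nothing is assumed here about the topology of $M$. For aspherical manifolds a lower curvature bound suffices and the constants are explicit.

\head{1.1.B. Aspherical Theorem.} \emph{Let $M^n$ be closed and aspherical, with $K\ge-1$. Then $\Gamma$ is virtually nilpotent in each of the following cases:}

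$\bullet_1$ \emph{$\Gamma'$ is nilpotent and $D\le\frac1{64n}$;}

$\bullet_2$ \emph{$\Gamma$ is virtually solvable and $D\le\frac1{128n^2}$.}

\head{1.1.C. Solvmanifold Corollary.} \emph{Let $\varepsilon_{sol}(n)$ be the supremum of those $\varepsilon$ for which every $n$-dimensional solvmanifold that carries an $\varepsilon$-flat metric, not necessarily locally homogeneous, is diffeomorphic to an infranilmanifold. Then}
$$\frac1{(64n)^2}\le\varepsilon_{sol}(n)\le\frac1{(n-2)^2},\qquad n\ge3.$$

\emph{Proof.} The upper bound is $[\mathrm{Sol}]$. For the lower bound, note that solvmanifolds are aspherical with $\Gamma'$ nilpotent, so $\Gamma$ is virtually nilpotent by $\bullet_1$. Being finitely generated and torsion free, it is the fundamental group of an infranilmanifold. Compact infrasolvmanifolds with isomorphic fundamental groups are diffeomorphic [Ba2004]. QED.

\subsection{Statements with No Dependence on the Dimension}

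\textbf{Resonant characters.} A homomorphism $\chi:\Gamma\to\C^*$ is \emph{resonant} if $H^1(\Gamma;\C_\chi)\ne0$. Equivalently, there is an action of $\Gamma$ on $\C$ of the form
$$z\mapsto\chi(\gamma)z+b(\gamma)$$
with no fixed point.

\head{1.2.A. Fibration Theorem.} \emph{If $K\ge-1$ and $D\le\frac1{100}$, then every non-zero class in $H^1(M;\R)$ is represented by a closed $1$-form without zeros. Consequently $\Gamma'$ is finitely generated, and $M$ fibres over the circle if $b_1(M)>0$.}

\medskip
Let $X$ be the universal covering of $M$ and fix $p\in X$. For each $\gamma\in\Gamma$ choose a minimizing geodesic from $p$ to $\gamma p$, and let $P_\gamma$ be parallel transport along it. The \emph{holonomy} of $\gamma$ is
$$R_\gamma=(d\gamma_p)^{-1}\circ P_\gamma\in O(T_pX)=O(n).$$

\head{1.2.B. Holonomy Theorem.} \emph{There are absolute constants $c_0,C_0>0$ with the following property. Let $|K|\le1$ and $D\le c_0$, let $\chi$ be resonant and let $d(p,\gamma p)\le2D$. Then $\chi(\gamma)$ lies within distance $C_0D$ of an eigenvalue of $R_\gamma$.}

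\medskip
\emph{About the Proof of} 1.1.A. The eigenvalues of $\gamma$ on $\Gamma'/\Gamma''$ are algebraic integers, whose degrees we do not control. By 1.2.B, however, all their conjugates lie in $n$ small discs centred on the unit circle. We show in section 2 that this forces them to be roots of unity.

\subsection{Remarks, Earlier Work and the Plan of the Paper}

Solvmanifolds of the kind used in $[\mathrm{Sol}]$ are classical examples in this subject (compare [Gr1978], [BK1981]), and no novelty is claimed for the upper bound. The contribution of this paper is the matching lower bound.

With constants that depend on $n$ in an unspecified way, the conclusions of 1.1.A and 1.1.B follow from the theorem of Fukaya and Yamaguchi [FY1992], and the fibering in 1.2.A goes back to Yamaguchi [Ya1991].

The usual quantitative approach is to compare the growth of $\Gamma$ with the volume growth of $X$. For solvable groups this leads to Mahler measures [Br2007], and Dobrowolski's inequality [Do1979] then loses a power of the logarithm of the degree. Removing this loss along that route raises Lehmer's problem. We use sectional curvature to control each eigenvalue separately instead. To my knowledge, the sharp order in 1.1.A and 1.1.C has not been obtained before.

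Several ingredients are borrowed.
\begin{itemize}
\item Section 2 follows Dimitrov's proof of the Schinzel--Zassenhaus conjecture [Di2019]. The congruence modulo $4$ and the use of P\'olya's theorem are his. What we add is a capacity estimate for unions of sectors, which eliminates the degree.
\item Gradient flows of semiconcave functions were applied to almost non-negative curvature by Kapovitch, Petrunin and Tuschmann [KPT2010].
\item The two-sided smoothing is a version of the regularization of Lasry and Lions [LL1986]; for manifolds see [Be2007] and [AF2015].
\item Passing from the Bieri--Neumann--Strebel invariant and resonant characters to solvable quotients is the scheme used by Delzant for K\"ahler groups [De2010].
\end{itemize}

Section 2 is arithmetic. In section 3 we prove 1.2.A and bound the moduli of resonant characters. In section 4 we prove 1.2.B, and in section 5 we deduce 1.1.A and 1.1.B. Section 6 states what remains open.

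\section{Capacity of Sectors and Clustered Algebraic Integers}

\textbf{2.A. Cluster Theorem.} \emph{Let $\alpha\ne0$ be an algebraic integer with conjugates $\alpha_1,\dots,\alpha_N$, and let $r>0$. Suppose that $|\alpha_i|\le e^r$ for all $i$ and that the closed $r$-neighbourhood $\Theta\subset\R/2\pi\Z$ of the set $\{\arg\alpha_i\}$ has length at most $1/8$. Then $\alpha$ is a root of unity.}

\medskip
The condition on $\Theta$ holds automatically for $r=1/(16N)$. This case is Dimitrov's theorem with a smaller constant.

\head{2.B. Sector Lemma.} \emph{Let $E\subset\R/2\pi\Z$ be a non-empty finite union of closed arcs, whose complementary arcs have lengths $\beta_1,\dots,\beta_k$, $k\ge1$. Then the logarithmic capacity of the set $Y_E=\{\rho e^{i\theta}:0\le\rho\le1,\ \theta\in E\}$ satisfies}
$$\log\capa Y_E\le-\frac2{\pi^4}\sum_j\beta_j^2 .$$

\emph{Proof.} Write $I(\nu)=-\iint\log|z-z'|\,d\nu\,d\nu$. Let $\mu$ be the equilibrium measure of $Y_E$ and let $\sigma$ be the uniform probability measure on the unit circle. The potential of $\sigma$ vanishes on the closed unit disc, so
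$$I(\sigma-\mu)=I(\mu)=-\log\capa Y_E .$$
The potential $U$ of $\sigma-\mu$ satisfies $-\Delta U=2\pi(\sigma-\mu)$ and $\int|\nabla U|^2=2\pi I(\sigma-\mu)$. By Cauchy--Schwarz,
$$\Big(\int f\,d(\sigma-\mu)\Big)^2\le\frac{I(\sigma-\mu)}{2\pi}\int_\C|\nabla f|^2\leqno(*)$$
for Lipschitz functions $f$ with compact support.

In the coordinates $z=e^{s+i\theta}$, let $f=0$ for $\theta\in E$, and let
$$f=\beta_j\,e^{-\pi|s|/\beta_j}\sin\frac{\pi(\theta-\theta_j)}{\beta_j}$$
over the $j$-th complementary arc $(\theta_j,\theta_j+\beta_j)$. Applying $(*)$ to $\max(f-\eta,0)$ and letting $\eta\to0$ shows that $(*)$ holds for this $f$. The function $f$ vanishes on $Y_E$, and
$$\int f\,d\sigma=\frac1{\pi^2}\sum\beta_j^2,\qquad\int|\nabla f|^2=\pi\sum\beta_j^2 .$$
Substitution in $(*)$ gives the lemma. QED.

\head{2.C. P\'olya's Rationality Theorem} [Po1928]. \emph{Let $Y\subset\C$ be compact, with connected complement and $\capa Y<1$. If a function is holomorphic on $(\C\cup\{\infty\})\setminus Y$ and its expansion at infinity has integer coefficients, then it is rational.}

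\head{Proof of 2.A.} We use induction on $N$.

\emph{Step 1. Opposite conjugates.} Suppose that two conjugates are opposite. Then the minimal polynomial of $\alpha$ is even, $\alpha^2$ has degree $N/2$, and $\Theta$ is invariant under the shift by $\pi$. The $2r$-neighbourhood of $\{\arg\alpha_i^2\}$ is the image of $\Theta$ under doubling, so it has the same length as $\Theta$. The induction hypothesis applies to $\alpha^2$ and $2r$. We may thus assume that the $\alpha_i^2$ are distinct.

\emph{Step 2. Integrality.} Put $Q_m(x)=\prod_i(1-\alpha_i^mx)\in\Z[x]$. For an integer polynomial $Q=U(x^2)+xV(x^2)$ let $Q^\sharp=U(x)^2-xV(x)^2$, so that $Q_{2m}=Q_m^\sharp$. We have $Q^\sharp\equiv Q$ modulo $2$, and the class of $Q^\sharp$ modulo $4$ depends only on the class of $Q$ modulo $2$. Hence $Q_4\equiv Q_2$ modulo $4$.

Since $\sqrt{1+4y}\in\Z[[y]]$, the function
$$F(z)=\sqrt{\frac{Q_4(1/z)}{Q_2(1/z)}}=\Big(\prod_i\frac{z-\alpha_i^4}{z-\alpha_i^2}\Big)^{1/2}$$
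has an integer expansion at infinity.

\emph{Step 3. Capacity.} Let $E$ be the union of the images of $\Theta$ under multiplication by $2$ and by $4$. Each component of $\Theta$ has length at least $2r$. So $E$ has at most $1/(8r)$ components, and its length is at most $3/4$. Therefore
$$\sum\beta_j^2\ge8r\,(2\pi-3/4)^2>244\,r.$$
By 2.B, the set $Y=e^{4r}Y_E$ satisfies
$$\log\capa Y\le4r-488\,\pi^{-4}r<0 .$$
This set is star-shaped and contains all the $\alpha_i^2$ and $\alpha_i^4$. Its complement in the sphere is simply connected, so $F$ is holomorphic there. By 2.C, $F$ is rational.

\emph{Step 4. Conclusion.} All zeros and poles of $F^2$ have even order. As the $\alpha_i^2$ are distinct, each of them must occur among the $\alpha_j^4$. Hence squaring permutes the finite set $\{\alpha_i^2\}$, and $\alpha$ is a root of unity. QED.

\section{Semiconcave Functions and Gradient Flows for $K\ge-1$}

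\textbf{The norm of a class.} For $\phi\in\mathrm{Hom}(\Gamma,\R)=H^1(M;\R)$, call $u:X\to\R$ a \emph{$\phi$-function} if
$$u(\gamma x)=u(x)+\phi(\gamma).$$
Let $\|\phi\|$ be the least Lipschitz constant of a $\phi$-function. It is attained, by the Arzel\`a--Ascoli theorem, and
$$|\phi(\gamma)|\le\|\phi\|\,d(p,\gamma p).$$
All bounds on Hessians below refer to their eigenvalues, that is, to the operator norm.

\head{3.A. One-Sided Smoothing Lemma.} \emph{Let $K\ge-1$ and fix $t,\eta>0$. There is an operation $u\mapsto u^*$ on locally Lipschitz functions on $X$, which commutes with $\Gamma$ and with addition of constants and has the following property. If $|du|\le1$ on the ball $B(x,3t)$, then $u^*$ is smooth near $x$ and satisfies at $x$}
$$|u^*-u|\le t,\qquad|du^*|\le1+\eta,\qquad\Hess u^*\le\coth t+\eta .$$
\emph{Locally uniform convergence of such functions $u$ implies $C^\infty$ convergence of $u^*$ near $x$.}

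\emph{Proof.} Let
$$v(z)=\min_{d(z,y)\le2t}\Big(u(y)+\frac{d(z,y)^2}{2t}\Big).$$
For $z\in B(x,t)$, a minimizer $y$ has $d(z,y)\le t$, since otherwise moving $y$ towards $z$ would decrease the value. It follows that $u-t/2\le v\le u$ and $|dv|\le1$ on $B(x,t)$.

The function $u(y)+d(\cdot,y)^2/2t$ touches $v$ from above at $z$. Hessian comparison gives $\Hess(d^2/2)\le d\coth d$ in the barrier sense. Hence $\Hess v\le\coth t$ in this sense.

Now apply Riemannian convolution [GW1979]:
$$u^*(z)=\int_{\R^n}v\big(\exp_z(\epsilon\,e_z\xi)\big)\,\kappa(\xi)\,d\xi .$$
Here $\kappa$ is a smooth radial probability density supported in the unit ball, and $e_z:\R^n\to T_zX$ is a local orthonormal frame, whose choice does not affect the integral. For $\epsilon$ below the injectivity radius, this is an integral operator with smooth kernel.

The maps $z\mapsto\exp_z(\epsilon\,e_z\xi)$ tend to the identity in $C^2$ as $\epsilon\to0$, uniformly by the compactness of $M$. They send unit speed geodesics to curves with speed $1+o(1)$ and acceleration $o(1)$. Composition with them, and averaging, therefore change the bounds on $dv$ and $\Hess v$ by $o(1)$, uniformly in $u$ and $x$. It remains to fix a small $\epsilon=\epsilon(M,t,\eta)$. QED.

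\head{3.B. No Critical Points Lemma.} \emph{Let $K\ge-1$, $D\le\frac1{100}$ and $\|\phi\|=1$. Then there is a smooth $\phi$-function $g$ with}
$$0.72\le|dg|\le1.01,\qquad\Hess g\le1.01 .$$

\emph{Proof.} Apply 3.A, with $t=3$ and $\eta=0.005$, to a $1$-Lipschitz $\phi$-function. This gives a $\phi$-function $g$ with both upper bounds.

Since $\|\phi\|=1$, there is a point $z$ with $|dg(z)|\ge1$. Follow the geodesic from $z$ in the direction of $-\nabla g$ for length $0.14$. Its endpoint $y$ satisfies
$$g(z)-g(y)\ge0.14-\tfrac{1.01}2(0.14)^2 .$$
The function $|dg|$ is $\Gamma$-invariant, so it suffices to bound it at points $x$ with $d(x,y)\le0.01$. For these, $d(x,z)\le0.15$ and $g(x)\le g(y)+0.0101$. Thus
$$0.12\le g(z)-g(x)\le0.15\,|dg(x)|+\tfrac{1.01}2(0.15)^2,$$
which gives $|dg(x)|\ge0.72$. QED.

\head{Proof of the Fibration Theorem 1.2.A.} The form $dg$ descends to $M$, represents $\phi$ and has no zeros. The existence of a fibration over the circle is then Tischler's theorem [Ti1970].

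For the assertion about $\Gamma'$ we use two results of [BNS1987]: a class represented by a closed form without zeros belongs to the invariant $\Sigma(\Gamma)$, and $\Gamma'$ is finitely generated if and only if $\Sigma(\Gamma)$ contains all non-zero classes. QED.

\head{3.C. Modulus Inequality.} \emph{Let $K\ge-1$, $D\le\frac1{100}$ and $\phi\in\mathrm{Hom}(\Gamma,\R)$. Suppose that a subgroup $\Gamma_0\subset\Gamma$ of finite index has a resonant character $\chi$ with $\log|\chi|=\phi|_{\Gamma_0}$. Then}
$$\|\phi\|\le2 .$$

\emph{Proof.} Suppose that $L=\|\phi\|>2$. Let $g$ be given by 3.B for the class $-\phi/L$, and let $F_\tau$ be the flow of $\nabla g$. This flow commutes with $\Gamma$, and for $\tau\ge0$
$$g\circ F_\tau\ge g+0.51\,\tau,\qquad|dF_\tau|\le e^{1.01\,\tau}.$$

Take an affine action $z\mapsto\chi(\gamma)z+b(\gamma)$ of $\Gamma_0$ with no fixed point. A partition of unity provides a smooth $\Gamma_0$-equivariant map $w:X\to\C$. The function $|dw|e^{Lg}$ is $\Gamma_0$-invariant, so it is bounded by some number $C$. The equivariant maps $w_\tau=w\circ F_\tau$ then satisfy
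$$|\partial_\tau w_\tau|\le1.01\,Ce^{-Lg}e^{-0.51L\tau},\qquad|dw_\tau|\le Ce^{-Lg}e^{(1.01-0.51L)\tau}.$$
By the first inequality, $w_\tau$ converges as $\tau\to\infty$. By the second, the limit is constant. The value of a constant equivariant map is a fixed point, which is a contradiction. QED.

\section{Almost Parallel Twisted Forms for $|K|\le1$}

\subsection{Two-Sided Smoothing}

\textbf{4.1.A. Two-Sided Smoothing Lemma.} \emph{Let $|K|\le1$. Let $u$ be locally Lipschitz on $X$, with $|du|\le1$ on the $5$-neighbourhood of an open set $\Omega$. Then there is a smooth function $Su$ on $\Omega$ with}
$$|Su-u|\le2,\qquad|dSu|\le2,\qquad|\Hess Su|\le11 .$$
\emph{The value $Su(x)$ does not depend on $\Omega$. The operation $S$ commutes with $\Gamma$ and with addition of constants, and it is continuous in the sense of} 3.A.

\emph{Proof.} Let $f=u^*$, with $t=1$ and $\eta=1/2$. On the $1$-neighbourhood of $\Omega$ we have $|f-u|\le1$, $|df|\le2$ and $\Hess f\le2$. For $y$ in this neighbourhood put
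$$\Psi_\tau(y)=\exp_y(-\tau\nabla f(y)),\qquad0\le\tau\le s=\tfrac1{10}.$$

\emph{Step 1. Riccati bounds.} In a parallel frame along $\tau\mapsto\Psi_\tau(y)$, the differential $J(\tau)=d\Psi_\tau$ solves
$$J''=-\mathcal RJ,\qquad J(0)=\mathrm{Id},\qquad J'(0)=-\Hess f(y),$$
where the Jacobi operator $\mathcal R$ is symmetric and $|\mathcal R|\le4$. As long as $J$ is invertible, the symmetric matrix $B=-J'J^{-1}$ satisfies $B'=B^2+\mathcal R$. Its largest and smallest eigenvalues obey
$$b_{\max}'\le b_{\max}^2+4,\qquad b_{\min}'\ge b_{\min}^2-4,\qquad b_{\max}(0)\le2 .$$
So $B$ stays bounded on $[0,s]$, the matrix $J$ stays invertible, and
$$-11<-2\coth2s\le B(s)\le2\tan(2s+\pi/4)<4 .$$

\emph{Step 2. Inversion.} Fix $x\in\Omega$ and consider the solutions $(\tau,y)\in[0,s]\times B(x,1)$ of $\Psi_\tau(y)=x$. They satisfy $d(x,y)\le1/5$, so they form a compact set. By Step 1 this set is a covering of $[0,s]$, and it has exactly one point over $\tau=0$. Hence there is a unique $y\in B(x,1)$ with $\Psi_s(y)=x$, and it depends smoothly on $x$. Define
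$$Su(x)=f(y)-\tfrac s2|df(y)|^2 .$$

\emph{Step 3. Derivatives.} The subtracted term is the energy of the geodesic $\tau\mapsto\Psi_\tau(y)$. By the first variation formula,
$$\nabla Su(x)=-\partial_\tau\Psi_\tau(y)\big|_{\tau=s}.$$
Therefore $|dSu(x)|=|df(y)|\le2$ and $\Hess Su(x)=B(s)$. Also $|Su(x)-f(x)|\le\frac25+\frac15$. The remaining assertions follow from the construction and the implicit function theorem. QED.

\subsection{Proof of the Holonomy Theorem}

Let $D\le\frac1{100}$, let $\chi$ be resonant, and fix an action $z\mapsto\chi(\gamma)z+b(\gamma)$ with no fixed point. Complex covectors carry the Hermitian norm, and $C_1,C_2,C_3$ denote absolute constants.

\head{Step 1. \emph{The weight.}} Put $\phi=\log|\chi|$. By 3.C there is a $2$-Lipschitz $\phi$-function $u$. Then $h=2S(u/2)$ is a smooth $\phi$-function on $X$ with
$$|dh|\le4,\qquad|\Hess h|\le22 .$$

\head{Step 2. \emph{An almost minimal map.}} For a smooth equivariant map $w:X\to\C$, the function $|dw|e^{-h}$ is $\Gamma$-invariant. Let $\mathcal N(w)$ be its maximum.

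The infimum of $\mathcal N$ is positive. Indeed, if $\mathcal N(w_k)\to0$, then
$$b(\gamma)+(\chi(\gamma)-1)w_k(p)=w_k(\gamma p)-w_k(p)\to0$$
for all $\gamma$. Coboundaries form a space of dimension at most one, which is closed under pointwise limits. So $b$ would be a coboundary, and the action would have a fixed point.

Rescale $b$ so that this infimum is $1$, and choose $w$ with $\mathcal N(w)\le2$.

\head{Step 3. \emph{Equivariant smoothing.}} The operation $S$ is not linear. We restore equivariance by averaging it over the similarities of $\C$.

For real $\sigma$ and $\theta$ let
$$\Omega_\sigma=\{h<\sigma+1\},\qquad u_{\sigma,\theta}=e^{-\sigma-22}\re(e^{i\theta}w).$$
On the $5$-neighbourhood of $\Omega_\sigma$ we have $h<\sigma+21$, so $|du_{\sigma,\theta}|<1$ there. Define on $\Omega_\sigma$
$$w_\sigma=\frac{e^{\sigma+22}}\pi\int_0^{2\pi}e^{-i\theta}\,Su_{\sigma,\theta}\,d\theta .$$
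Since $\frac1\pi\int_0^{2\pi}e^{-i\theta}\re(e^{i\theta}z)\,d\theta=z$, Lemma 4.1.A gives
$$|w_\sigma-w|,\quad|dw_\sigma|,\quad|\Hess w_\sigma|\ \le\ C_1e^\sigma .$$
If $\chi(\gamma)=e^{\phi(\gamma)+i\psi}$, then
$$u_{\sigma+\phi(\gamma),\,\theta}\circ\gamma=u_{\sigma,\,\theta+\psi}+e^{-\sigma-\phi(\gamma)-22}\re(e^{i\theta}b(\gamma)).$$
As $S$ commutes with $\gamma$ and with addition of constants,
$$w_{\sigma+\phi(\gamma)}\circ\gamma=\chi(\gamma)\,w_\sigma+b(\gamma).$$

Fix once and for all a smooth probability density $\rho$ with compact support in $(-1,1)$. By the last identity, the smooth map
$$W(x)=\int_\R\rho(h(x)-\sigma)\,w_\sigma(x)\,d\sigma$$
is equivariant. Differentiate it twice under the integral sign. In the terms where all derivatives fall on $\rho(h-\sigma)$, we may replace $w_\sigma(x)$ by $w_\sigma(x)-w(x)$, because $\int\rho'=\int\rho''=0$. Together with Step 1 this gives
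$$|dW|\le C_2e^h,\qquad|\Hess W|\le C_2e^h .$$

\head{Step 4. \emph{An almost eigenvector.}} The $\Gamma$-invariant function $|dW|e^{-h}$ is $5C_2$-Lipschitz, and its maximum is at least $1$ by Step 2. Let $c_0=\min\big(\frac1{100},\frac1{10C_2}\big)$. If $D\le c_0$, then $\xi=dW_p$ satisfies
$$|\xi|\ge\tfrac12e^{h(p)}.$$

Let $d(p,\gamma p)\le2D$. Equivariance gives $dW_{\gamma p}\circ P_\gamma=\chi(\gamma)\,\xi\circ R_\gamma$. Integrating the Hessian bound along the geodesic from $p$ to $\gamma p$, we obtain
$$|\chi(\gamma)\,\xi-\xi\circ R_\gamma^{-1}|=|dW_{\gamma p}\circ P_\gamma-\xi|\le2D\,C_2e^{h(p)+8D}\le C_3D\,|\xi| .$$
The operator $\xi\mapsto\xi\circ R_\gamma^{-1}$ is unitary and has the same eigenvalues as $R_\gamma$. Hence one of these eigenvalues lies within $C_3D$ of $\chi(\gamma)$. QED.

\section{Proofs of the Metabelian and the Aspherical Theorems}

\textbf{Weights.} Let $G$ be a finitely generated group for which $A=G'/G''$ is finitely generated. The abelian group $G/G'$ acts on $A\otimes\C$ by conjugation. The characters that occur in a composition series of this representation are the \emph{weights} of $G$. Their values at $\gamma$ are the eigenvalues of an integer matrix.

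\head{5.A. Weight Lemma} (standard).

(a) \emph{Non-trivial weights are resonant.}

(b) \emph{If all weights have finite order, then every quotient of $G$ with nilpotent commutator subgroup is virtually nilpotent.}

\emph{Proof.} (a) The cohomology of the abelian group $G/G'$ with coefficients in a non-trivial character $\chi$ vanishes. The inflation--restriction sequence thus gives
$$H^1(G;\C_\chi)=\mathrm{Hom}_{G/G'}(A,\C_\chi).$$
This space is non-zero if $\chi$ is a weight.

(b) Let $G_1\supset G'$ be the subgroup of finite index on which all weights are trivial and which acts trivially on the torsion of $A$. It acts on $A$ nilpotently, so $G_1/G''$ is nilpotent. Hall's theorem [Ha1958] says that a group $H$ with a nilpotent normal subgroup $N$ is nilpotent whenever $H/N'$ is. Apply it to the images of $G_1$ and $G'$ in the given quotient. QED.

\medskip
We shall also use the standard fact that the fundamental group of a closed manifold of diameter $D$ is generated by the elements $\gamma$ with $d(p,\gamma p)\le2D$.

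\head{5.B. Proof of 1.1.A.} Let $c=\min\big(c_0,\frac1{64C_0}\big)$, where $c_0\le\frac1{100}$. By 1.2.A, the group $A=\Gamma'/\Gamma''$ is finitely generated.

Let $d(p,\gamma p)\le2D$, and let $\alpha\ne1$ be an eigenvalue of $\gamma$ on $A\otimes\C$. Every conjugate of $\alpha$ is also an eigenvalue and differs from $1$, so it is the value at $\gamma$ of a non-trivial weight. By 5.A(a) and 1.2.B, it lies within $\delta=C_0D$ of one of the $n$ eigenvalues of $R_\gamma$.

Put $r=2\delta$. The conjugates of $\alpha$ have moduli at most $e^r$, and their arguments lie within $r$ of a set of at most $n$ points. The $r$-neighbourhood of these arguments therefore has length at most
$$4nr=8nC_0D\le\tfrac18 .$$
By 2.A, $\alpha$ is a root of unity.

Thus the weights send a finite generating set to roots of unity. They have finite order, and 5.A(b) completes the proof. QED.

\head{5.C. Proof of 1.1.B.} Solvable Poincar\'e duality groups are polycyclic [Bi1972], so $\Gamma$ is virtually polycyclic, of Hirsch length $n$. By Mal'cev's theorem (see [Se1983]) it has a normal subgroup $\Gamma_0$ of finite index with $\Gamma_0'$ nilpotent. In case $\bullet_1$ take $\Gamma_0=\Gamma$.

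The group $A=\Gamma_0'/\Gamma_0''$ has rank at most $n$. Conjugation by $\Gamma$ acts on $A$ and permutes the weights of $\Gamma_0$. The stabilizer $\Gamma_\chi\supset\Gamma_0$ of a weight $\chi$ has index at most $n$, and it equals $\Gamma$ in case $\bullet_1$.

An $m$-sheeted connected covering of $M$ is a union of $m$ closed balls of radius $D$, so its diameter is at most $2mD$. In both cases, then,
$$\diam(X/\Gamma_\chi)\le\frac1{64n}<\frac1{100}.$$

The homomorphism $\log|\chi|:\Gamma_0\to\R$ is $\Gamma_\chi$-invariant, so it extends to a homomorphism $\phi_\chi:\Gamma_\chi\to\R$. By 5.A(a) and 3.C, applied to $X/\Gamma_\chi$, we have $\|\phi_\chi\|\le2$. This holds for every weight $\chi$.

Each $\gamma\in\Gamma$ has a power $\gamma^k\in\Gamma_0$, and $d(p,\gamma^kp)\le k\,d(p,\gamma p)$. It follows that all eigenvalues $\alpha$ of $\gamma$ on $A\otimes\C$ satisfy
$$|\alpha|\le e^{2d(p,\gamma p)}.$$
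If $d(p,\gamma p)\le\frac1{32n}$, then 2.A applies with $r=\frac1{16n}$, because $\alpha$ has at most $n$ conjugates. So all eigenvalues of such a $\gamma$ are roots of unity.

The group $\Gamma_\chi$ is generated by elements of this kind, and for them
$$\phi_\chi(\gamma)=\tfrac1k\log|\chi(\gamma^k)|=0.$$
Hence all weights of $\Gamma_0$ are unitary. By Kronecker's theorem their values are roots of unity, so they have finite order. By 5.A(b), the group $\Gamma_0$ is virtually nilpotent, and so is $\Gamma$. QED.

\section{Problems}

The Dimension Problem is solved above for solvmanifolds, and for the metabelian quotient of an arbitrary fundamental group. It remains open in general. Our arguments say nothing when $\Gamma$ is perfect, and they do not show that an $\varepsilon$-flat manifold is aspherical.

\head{Polynomial Problem.} Is there an absolute constant $C$ such that every closed $n$-manifold with $|K|D^2\le n^{-C}$ is an infranilmanifold? By $[\mathrm{Sol}]$, one would need $C\ge2$.

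\head{Infrasolv Problem.} For aspherical manifolds with virtually solvable fundamental groups, 1.1.B and $[\mathrm{Sol}]$ place the threshold for $|K|D^2$ between constant multiples of $n^{-4}$ and $n^{-2}$. The loss comes from the passage to the coverings $X/\Gamma_\chi$. Is $n^{-2}$ the right order here as well?

\section{References}
\begin{description}
\item[{[AF2015]}] D. Azagra, J. Ferrera, \emph{Regularization by sup--inf convolutions on Riemannian manifolds: an extension of Lasry--Lions theorem to manifolds of bounded curvature}, J. Math. Anal. Appl. 423 (2015).
\item[{[Ba2004]}] O. Baues, \emph{Infra-solvmanifolds and rigidity of subgroups in solvable linear algebraic groups}, Topology 43 (2004).
\item[{[Be2007]}] P. Bernard, \emph{Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\item[{[Bi1972]}] R. Bieri, \emph{Gruppen mit Poincar\'e-Dualit\"at}, Comment. Math. Helv. 47 (1972).
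\item[{[BK1981]}] P. Buser, H. Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).
\item[{[BNS1987]}] R. Bieri, W. Neumann, R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987).
\item[{[Br2007]}] E. Breuillard, \emph{On uniform exponential growth for solvable groups}, Pure Appl. Math. Q. 3 (2007).
\item[{[De2010]}] T. Delzant, \emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. 348 (2010).
\item[{[Di2019]}] V. Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545.
\item[{[Do1979]}] E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).
\item[{[FY1992]}] K. Fukaya, T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).
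\item[{[Gr1978]}] M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).
\item[{[GW1979]}] R. Greene, H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\item[{[Ha1958]}] P. Hall, \emph{Some sufficient conditions for a group to be nilpotent}, Illinois J. Math. 2 (1958).
\item[{[KPT2010]}] V. Kapovitch, A. Petrunin, W. Tuschmann, \emph{Nilpotency, almost nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of Math. 171 (2010).
\item[{[LL1986]}] J.-M. Lasry, P.-L. Lions, \emph{A remark on regularization in Hilbert spaces}, Israel J. Math. 55 (1986).
\item[{[Po1928]}] G. P\'olya, \emph{\"Uber gewisse notwendige Determinantenkriterien f\"ur die Fortsetzbarkeit einer Potenzreihe}, Math. Ann. 99 (1928).
\item[{[Ru1982]}] E. Ruh, \emph{Almost flat manifolds}, J. Differential Geom. 17 (1982).
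\item[{[Se1983]}] D. Segal, \emph{Polycyclic Groups}, Cambridge University Press (1983).
\item[{[Ti1970]}] D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970).
\item[{[Ya1991]}] T. Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound}, Ann. of Math. 133 (1991).
\end{description}

\end{document}
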